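\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\def\C{\mathbb{C}}
\def\P{{\rm P}}
\def\E{{\rm E}}
\def\1{\mathbf{1}}
\def\re{{\rm Re}}
\def\im{{\rm Im}}
\def\tr{{\rm tr}}
\def\dv{{\rm div}\,}
\def\Ov{\mathcal{O}}
\def\eps{\varepsilon}
\def\wG{\widetilde G}
\def\wR{\widetilde R}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Diffusion limit of the eigenvalue processes\\ of the Elliptic Ginibre Ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the matrix Brownian motion of the elliptic Ginibre ensemble with hermiticity parameter $-1<\tau<1$, started from an arbitrary bounded matrix. Yabuoku's stochastic differential equations for its eigenvalues are not closed, because their quadratic variations are given by the eigenvector overlaps. We prove that they close as the matrix size tends to infinity. Along every eigenvalue path in the bulk, the overlaps and the drift average in time to explicit functions of the position, and the paths converge to independent diffusions in the plane. As a corollary, we prove the conjecture of Bourgade and Dubach that Ginibre eigenvalues move like independent Brownian motions on all mesoscopic time scales.
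\end{abstract}

\section{Introduction}

Dyson \cite{Dyson} found that the eigenvalues of a hermitian Brownian motion, with entries of variance $t/N$, solve the closed system
\begin{align}\label{dyson}
d\lambda_i(t)=\frac{dB_i(t)}{\sqrt N}+\frac1N\sum_{j(\neq i)}\frac{dt}{\lambda_i(t)-\lambda_j(t)},\qquad i=1,\cdots,N.
\end{align}
As $N\to\infty$ the noise disappears, and the spectrum is transported by a deterministic flow \cite{RS,AGZ}.

We determine the corresponding limit for the elliptic Ginibre ensemble (EGE) \cite{SCSS}, which joins the Ginibre ensemble ($\tau=0$) to the Gaussian unitary ensemble ($\tau=1$). For finite $N$, Yabuoku \cite[Theorem 2.1]{Yab} proved that the eigenvalues never collide, that their drift is $\tau$ times the drift in \eqref{dyson}, and that their quadratic variations are given by the eigenvector overlaps $\Ov_{ij}$. The case $\tau=0$ is in \cite{BD,GW}, and equations for the overlaps themselves were derived in \cite{EKY}. The overlaps are not functions of the eigenvalues, so these results do not identify the law of an eigenvalue path.

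Much is known about overlaps at a fixed time. For the Ginibre ensemble, Chalker and Mehlig \cite{CM} found $\E[\Ov_{11}\mid\lambda_1=z]\sim N(1-|z|^2)$; see \cite{CFW} for EGE. The ratio $\Ov_{11}/N$ does not concentrate. Its limit is an inverse gamma variable of infinite variance \cite{BD,Fyo}, and this law is universal \cite{Osman}. For an arbitrary initial matrix, the limiting eigenvalue distribution is a Brown measure \cite{Sniady}, computed in \cite{Zhong,BYZ}.

The known large $N$ results on the dynamics concern moments or sums over many eigenvalues. Burda et al.\ \cite{Burda} coupled the density and the mean overlap through a Burgers equation. Bourgade, Cipolloni and Huang \cite{BCH} obtained the space-time fluctuations of linear statistics and averaged correlations of overlaps. For a single eigenvalue, Bourgade and Dubach \cite[Corollary 1.6]{BD} computed the mean square displacement in the stationary Ginibre dynamics, and Cipolloni, Erd\H{o}s, Henheik and Schr\"oder \cite{CEHS} proved a diffusive lower bound for i.i.d.\ matrices. After their corollary, Bourgade and Dubach conjectured that, conditionally on $\lambda_1(0)=z$ and for $N^{-1+c}<h<N^{-c}$, the process
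\[
t\longmapsto\frac{\lambda_1(ht)-z}{\sqrt{h(1-|z|^2)}}
\]
converges to a complex Brownian motion, and that different eigenvalues have independent limits. We know of no earlier proof of this conjecture.

Our main result (Theorem \ref{thm1}) closes Yabuoku's equations in the limit, for every $-1<\tau<1$ and arbitrary bounded initial matrices. It replaces the drift and the overlaps by explicit functions of time and position, simultaneously for all eigenvalues in the bulk and on all time intervals longer than $N^{-1+c}$. Consequently the eigenvalue paths converge to independent diffusions (Theorem \ref{thm2}), even if they start next to each other. In contrast with \eqref{dyson}, the noise survives in the limit. The conjecture of Bourgade and Dubach follows (Corollary \ref{cor1}).

The proof rests on two exact identities, which express the diagonal overlap and the drift through divergences of vector fields on the space of matrices (Lemma \ref{lemdiv}). We control time integrals of divergences by the forward-backward martingale decomposition of Lyons and Zheng \cite{LZ}, in the spirit of Kipnis and Varadhan \cite{KV}. The estimates at a fixed time use the local law of \cite{CEHS} and the partial Schur decomposition \cite{EKS,Fyo}. The use of the latter for deformed Ginibre matrices, with an approximately Gaussian eigenvector, follows Maltsev and Osman \cite{MO,Osman}.

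Section 2 describes the model and states the results. Section 3 contains the proofs. The Appendix collects facts on martingales, resolvents, determinants and Brown measures.

\section{Settings and Main Results}

We write $\|\cdot\|$ and $\|\cdot\|_2$ for the operator and Frobenius norms, and $\phi_N:=N^{-1}\tr$. An event holds \emph{with overwhelming probability} (w.o.p.) if, for every $D$, its probability is at least $1-N^{-D}$ for large $N$.

Fix $-1<\tau<1$. Let $A_N$ be deterministic $N\times N$ complex matrices such that
\begin{align}\label{init}
\sup_N\|A_N\|<\infty,\qquad A_N\to a\ \text{ in $*$-moments},
\end{align}
where $a$ belongs to a von Neumann algebra with a faithful normal tracial state $\phi$. Every bounded sequence has such a subsequence. We assume neither normality nor simple spectrum. The process of EGE is
\begin{align}\label{model}
J(t):=A_N+\sqrt{\frac{1+\tau}{2N}}\,H_1(t)+\sqrt{-1}\sqrt{\frac{1-\tau}{2N}}\,H_2(t),\qquad t\ge0,
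\end{align}
where $H_1,H_2$ are independent hermitian Brownian motions started at $0$, with entries of variance $t$.

At each fixed positive time the spectrum is almost surely simple. We apply \cite[Theorem 2.1]{Yab} from such times. The eigenvalues form continuous paths $\lambda_1(t),\cdots,\lambda_N(t)$, which are distinct for all $t>0$. If $P_i$ is the spectral projection of $\lambda_i$, that theorem reads, in our normalization,
\begin{gather}
d\lambda_i=\tr(P_i\,dJ)+\tau b_i\,dt,\qquad b_i:=\frac1N\sum_{j(\ne i)}\frac1{\lambda_i-\lambda_j},\label{sde}\\
d\langle\lambda_i,\overline{\lambda_j}\rangle_t=\frac{\Ov_{ij}}N\,dt,\qquad
d\langle\lambda_i,\lambda_j\rangle_t=\frac{\tau\delta_{ij}}N\,dt,\qquad \Ov_{ij}:=\tr(P_iP_j^*).\label{qv}
\end{gather}

We now define the limiting coefficients. Let $\mathsf x_t$ be a semicircular Brownian motion free from $a$, and put
\[
\gamma:=1-|\tau|,\qquad s:=\gamma t,\qquad a_t:=a+\sqrt\tau\,\mathsf x_t,\qquad M:=a_t-z,
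\]
where $\sqrt\tau$ is imaginary for $\tau<0$. For $t>0$ and $z\in\C$, let $y=y(t,z)$ be the positive solution of
\begin{align}\label{defy}
\phi\bigl((M^*M+y)^{-1}\bigr)=\frac1s,
\end{align}
and let $y=0$ if there is none. The left side is strictly decreasing in $y$, so $y(t,z)$ is continuous. Also $y\le s$. The \emph{bulk} is the open set $\Omega:=\{(t,z):t>0,\ y>0\}$, with time sections $\Omega_t$. On $\Omega$ we put $R:=(M^*M+y)^{-1}$, $\wR:=(MM^*+y)^{-1}$ and
\begin{align}\label{coef}
\pi\rho:=y\,\phi(R\wR)+\frac{|\phi(R^2M)|^2}{\phi(R^2)},\qquad
\beta:=-\phi(RM^*),\qquad
\sigma^2:=\frac{y}{s^2\pi\rho}.
\end{align}
These functions are continuous on $\Omega$ together with all their derivatives in $z,\bar z$, and $\rho,\sigma>0$.

Let $\mu_t$ be the Brown measure of $a_t+\mathsf c_s$, where $\mathsf c_s$ is a free circular element of variance $s$. In particular, $\mu_0$ is the Brown measure of $a$. For $t>0$, $\mu_t$ is the limiting eigenvalue distribution of $J(t)$, and $\mu_t(\Omega_t)=1$ (see subsection 3.3 and Lemma \ref{lemA4}).

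\begin{theorem}\label{thm1}
Let $-1<\tau<1$ and assume \eqref{init}. Let $K\subset\Omega$ be compact and $\eps>0$. Then the following holds with overwhelming probability. For every $i$ and every interval $I$ such that $(t,\lambda_i(t))\in K$ for all $t\in I$,
\begin{align}
\Bigl|\int_I\bigl(b_i(t)-\beta(t,\lambda_i(t))\bigr)dt\Bigr|&\le\eps|I|+N^{-1+\eps},\label{m1}\\
\Bigl|\int_I\Bigl(\frac{\Ov_{ii}(t)}N-\sigma^2(t,\lambda_i(t))\Bigr)dt\Bigr|&\le\eps|I|+N^{-1+\eps}.\label{m2}
\end{align}
Moreover, for every $j\ne i$ such that also $(t,\lambda_j(t))\in K$ for all $t\in I$,
\begin{align}\label{m3}
\int_I\frac{|\Ov_{ij}(t)|}N\,dt\le\eps|I|+N^{-1+\eps}.
\end{align}
\end{theorem}

The limiting equation for one eigenvalue is therefore
\begin{align}\label{limit}
dZ_t=\sigma(t,Z_t)\,dB_t+\tau\beta(t,Z_t)\,dt,
\end{align}
where $B$ is a standard complex Brownian motion, $\langle B,\overline B\rangle_t=t$. It needs no boundary condition, whatever the operator $a$ is.

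\begin{prop}\label{prop1}
For every $(t_0,z)\in\Omega$, the solution of \eqref{limit} with $Z_{t_0}=z$ stays in $\Omega$ for all $t\ge t_0$, almost surely.
\end{prop}

Spaces of paths carry the topology of locally uniform convergence.

\begin{theorem}\label{thm2}
Let $-1<\tau<1$, assume \eqref{init}, and fix $t_0>0$. There are sets $\mathcal G_N$ of matrices, with $J(t_0)\in\mathcal G_N$ w.o.p., which have the following property. Let $X_N\in\mathcal G_N$, and let $z_{N,1},\cdots,z_{N,k}$ be distinct eigenvalues of $X_N$ with $z_{N,m}\to z_m\in\Omega_{t_0}$. The limits $z_m$ may coincide. Condition on $J(t_0)=X_N$, and let $\lambda_m$ be the path through $z_{N,m}$.
\begin{itemize}
\item[(i)] The paths $(\lambda_m(t))_{t\ge t_0}$, $m\le k$, converge jointly in law to independent solutions of \eqref{limit} started at $z_1,\cdots,z_k$.
\item[(ii)] If $h_N\to0$ and $h_N\ge N^{-1+c}$ for some $c>0$, the processes
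\[
\Bigl(\frac{\lambda_m(t_0+h_Nt)-\lambda_m(t_0)}{\sigma(t_0,z_m)\sqrt{h_N}}\Bigr)_{t\ge0},\qquad m\le k,
\]
converge jointly in law to independent standard complex Brownian motions.
\end{itemize}
Without conditioning, the following holds.
\begin{itemize}
\item[(iii)] The empirical measure $N^{-1}\sum_i\delta_{\lambda_i(\cdot)}$ on $C((0,\infty),\C)$ converges in probability to the law of the solution of \eqref{limit} with marginals $\mu_t$, $t>0$. This solution extends continuously to $t=0$. The convergence holds on $C([0,\infty),\C)$ if and only if the eigenvalue distribution of $A_N$ converges to $\mu_0$.
\end{itemize}
\end{theorem}

The last condition can fail. For a nilpotent Jordan block, all eigenvalues of $A_N$ vanish, while $\mu_0$ is uniform on the unit circle.

\begin{rem}\label{rem1}
Let $L(t,z):=\int\log|z-w|^2\mu_t(dw)$. We check in subsection 3.3 that, on $\Omega$,
\begin{align}\label{intr}
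\beta=\partial_zL,\qquad\pi\rho=\partial_z\partial_{\bar z}L,\qquad \pi\rho\,\sigma^2=\frac y{s^2}=\partial_tL+\tau\,\re(\beta^2).
\end{align}
For $a=0$ put $\zeta(z):=\frac{\re z}{1+\tau}+\sqrt{-1}\frac{\im z}{1-\tau}$. Then $\mu_t$ is uniform on the ellipse $|\zeta|^2<t$, in which $L=\log t-1+\frac{|z|^2-\tau\re(z^2)}{(1-\tau^2)t}$. Hence $\Omega_t$ is this ellipse, and \eqref{limit} becomes
\[
dZ_t=\sqrt{(1-\tau^2)\Bigl(1-\frac{|\zeta(Z_t)|^2}t\Bigr)}\,dB_t+\frac{\tau\,\overline{\zeta(Z_t)}}t\,dt.
\]
\end{rem}

The stationary Ginibre dynamics of \cite{BD} is the process $e^{-t/2}J(e^t)$ with $\tau=0$ and $A_N=0$. We denote its eigenvalue paths by $\lambda^{\rm st}_i$, with uniformly random labels.

\begin{cor}[Conjecture of Bourgade and Dubach]\label{cor1}
Fix $c>0$ and $|z|\le1-c$, and condition on $\lambda^{\rm st}_1(0)=z$. Let $i_1=1,i_2,\cdots,i_k$ be distinct labels, chosen from the data at time $0$, such that $|\lambda_{i_m}^{\rm st}(0)|\le1-c$ with probability tending to one. If $N^{-1+c}\le h_N\to0$, then
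\[
\Biggl(\frac{\lambda^{\rm st}_{i_m}(h_Nt)-\lambda^{\rm st}_{i_m}(0)}{\sqrt{h_N(1-|\lambda^{\rm st}_{i_m}(0)|^2)}}\Biggr)_{t\ge0},\qquad m\le k,
\]
converge jointly in law to independent standard complex Brownian motions. Moreover, $\lambda_1^{\rm st}$ itself converges to the solution of
\[
dZ_t=\sqrt{1-|Z_t|^2}\,dB_t-\tfrac12Z_t\,dt,\qquad Z_0=z.
\]
\end{cor}

\begin{rem}
We do not treat time windows of length $N^{-1+o(1)}$, or paths started at distance $o(1)$ from the edge. The proof needs $|\tau|<1$. For $\tau=1$ and hermitian $A_N$, the model is \eqref{dyson}.
\end{rem}

\section{Proofs of main results}

All statements concern the law of $J$. By comparing covariances, we may assume that
\[
J(t)=\Lambda(t)+W(t),\qquad\Lambda(t):=A_N+\sqrt{\tau/N}\,H(t),
\]
where $H$ is a hermitian Brownian motion and the entries of $W$ are independent complex Brownian motions of variance $s/N$, independent of $H$.

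We use the following bound of Banks, Kulkarni, Mukherjee and Srivastava \cite[Theorem 1.5]{BKMS}, stated after rescaling. For every deterministic $\Lambda$ and $r>0$, the eigenvalues of $\Lambda+W(t)$ satisfy
\begin{align}\label{bkms}
\E\sum_i\Ov_{ii}\1\{|\lambda_i|<r\}\le N^2r^2/s.
\end{align}

\subsection{Proof of Theorem \ref{thm1}}

Choose $0<t_*<T$ with $K\subset[t_*,T]\times\C$, and put
\[
\alpha:=\min\{\eps/6,1/20\},\qquad\nu:=\alpha/10,\qquad\eta:=N^{-1+\alpha}.
\]
Let $\eps_0>0$ be a constant which is sufficiently small in terms of $K$ and $\eps$. The positive constants $c,C$ do not depend on $N$ or $\eps_0$, and $N$ is always large.

Let $X$ be a matrix with simple spectrum and let $\lambda$ be one of its eigenvalues. Let $u,v$ be unit right and left eigenvectors, so that $P=uv^*/(v^*u)$ and $\Ov:=\tr(PP^*)=|v^*u|^{-2}$. Put
\[
Y:=X-\lambda,\qquad G:=(Y^*Y+\eta^2)^{-1},\qquad\wG:=(YY^*+\eta^2)^{-1}.
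\]
Locally, $\lambda$ and $P$ are holomorphic functions of $X$. For a smooth matrix-valued function $\xi=\xi(X,\lambda(X))$ we define $\dv\xi:=\sum_{k,\ell}\partial\xi_{k\ell}/\partial X_{k\ell}$, with Wirtinger derivatives.

\begin{lemma}\label{lemdiv}
Let $\xi_1:=P^*\wG Y$ and $\xi_2:=uu^*$. Then
\begin{align*}
\dv\xi_1&=\tr\,G-\Ov\,u^*\wG u,&\|\xi_1\|_2^2&\le\Ov\,u^*\wG u,\\
\dv\xi_2&=\sum_{\lambda_j\ne\lambda}\frac1{\lambda-\lambda_j},&\|\xi_2\|_2^2&=1.
\end{align*}
\end{lemma}

\begin{proof}
Write $\partial_E$ for the holomorphic derivative in the direction $E$. A term $BEB'$ in $\partial_E\xi$ contributes $\tr B\,\tr B'$ to the divergence, and a term $\tr(PE)B$ contributes $\tr(PB)$.

We have $\partial_EY=E-\tr(PE)$ and $\partial_EY^*=\partial_EP^*=0$. Since $1-Y^*\wG Y=\eta^2G$,
\[
\partial_E\xi_1=\eta^2P^*\wG\bigl(E-\tr(PE)\bigr)G,\qquad
\dv\xi_1=\eta^2\tr(P^*\wG)\,\tr\,G-\eta^2\tr(PP^*\wG G).
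\]
Now use $\eta^2\wG P^*=P^*$, $\eta^2GP=P$ and $PP^*=\Ov uu^*$. The bound on the norm follows from $\wG YY^*\wG\le\wG$.

With $S:=\sum_{\lambda_j\ne\lambda}P_j/(\lambda-\lambda_j)$, first order perturbation theory gives $\partial_E\xi_2=(1-uu^*)SEuu^*$. As $Su=0$, the divergence is $\tr\,S$.
\end{proof}

From now on we evaluate these functions along a path $(J(t),\lambda_i(t))$.

\begin{lemma}\label{lemfb}
Let $\xi$ be $\xi_1$ or $\xi_2$. Simultaneously for all intervals $I\subset[t_*,T]$,
\[
\int_I\Bigl(\frac1N\dv\xi-\frac1s\tr(\xi W^*)\Bigr)dt
\]
is the sum of the increments over $I$ of two continuous processes. The first is a local martingale if the paths are labelled at time $t_*$. The second is a local martingale in reversed time if they are labelled at time $T$. For each of the two, the bracket $\langle m,\overline m\rangle$ increases over $I$ by $(\gamma N)^{-1}\int_I\|\xi\|_2^2\,dt$.
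\end{lemma}

\begin{proof}
Consider the Riemann sums for $\int_I\tr(\xi\,dW^*)$. With left endpoints they converge in probability to the It\^o integral. The sums with right endpoints differ from them, in the limit, by
\[
\sum_{k,\ell}\int_Id\langle\xi_{k\ell},\overline{W_{k\ell}}\rangle_t=\frac\gamma N\int_I\dv\xi\,dt.
\]
Let $W'(r):=W(T-r)$, with the filtration generated by $W'$ and the whole path of $H$. It is a Brownian bridge to $0$, so $dW'=dW''-W'\,dr/(T-r)$, where $W''$ is a Brownian motion with the covariance of $W$. The process $\xi(T-r)$ is continuous and adapted to this filtration. Hence the sums with right endpoints converge to
\[
-\int_{T-I}\tr\bigl(\xi(T-r)\,dW''(r)^*\bigr)+\int_I\frac1t\tr(\xi W^*)\,dt.
\]
A random permutation of the labels does not affect convergence in probability. We equate the two expressions and divide by $\gamma$.
\end{proof}

The next lemma contains all the information that we need at a fixed time. Put $p:=\sqrt y/s$, and define $\theta_{ij}\in(0,\pi/2]$ by $\cos\theta_{ij}=|u_i^*u_j|$. We call a time $t$ \emph{bad for $i$} if $(t,\lambda_i(t))\in K$ and one of the following inequalities fails at $(J(t),\lambda_i(t))$:
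\begin{gather}
|\eta\,\phi_N(G)-p|\le\eps_0,\qquad|\eta\,u^*\wG u-p/\sigma^2|\le\eps_0,\label{g1}\\
|\tr(\xi_1W^*)|\le CN^{1/3}\Ov_{ii}^{1/2},\qquad|s^{-1}\tr(\xi_2W^*)-\beta|\le\eps_0,\label{g2}\\
|\lambda_i-\lambda_j|^2\cot^2\theta_{ij}\le C\eta\quad\text{for all $j\ne i$ with $(t,\lambda_j)\in K$}.\label{g3}
\end{gather}

\begin{lemma}\label{key}
If the constant $C$ above is large enough, then w.o.p.
\[
\sum_i\int_{t_*}^T\Ov_{ii}(t)\1\{t\text{ is bad for }i\}\,dt\le N^{-10}.
\]
\end{lemma}

We prove this in subsection 3.2. As $\Ov_{ii}\ge1$, it also bounds the measure of the bad times.

We have $\sup_{t\le T}(\|J\|+\|W\|)\le C$ w.o.p. By \eqref{bkms} and Markov's inequality, $\sum_i\int_{t_*}^T\Ov_{ii}\,dt\le e^{(\log N)^2}$ w.o.p. We use polynomially many local martingales $m$ below, and the bracket of each is at most $N^C$ times this integral. By Lemma \ref{lemA1}, w.o.p.\ their increments over all intervals $I$ satisfy
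\begin{align}\label{mod}
|m(I)|\le N^\nu\langle m,\overline m\rangle(I)^{1/2}+N^{-3}.
\end{align}
We work on the intersection of these events and the event of Lemma \ref{key}. The rest of the argument is pathwise. Let $I$ be any interval on which $(t,\lambda_i(t))\in K$.

\medskip\noindent\emph{The drift.}
Apply Lemmas \ref{lemdiv} and \ref{lemfb} to $\xi_2$, and use \eqref{g2} and \eqref{mod}. We get
\begin{align}\label{drift}
\Bigl|\int_I(b_i-\beta)\,dt\Bigr|\le\eps_0|I|+CN^\nu\sqrt{|I|/N}+N^{-2}\le2\eps_0|I|+N^{-1+3\nu}.
\end{align}
This proves \eqref{m1}.

\medskip\noindent\emph{The diagonal overlap.}
Put $\Theta:=N^{-1}\int_I\Ov_{ii}\,dt$ and apply the same lemmas to $\eta\xi_1$. We have
\[
\frac\eta N\dv\xi_1=\eta\,\phi_N(G)-\frac{\Ov_{ii}}N\,\eta\,u^*\wG u.
\]
At times which are not bad, \eqref{g2} gives $\eta|\tr(\xi_1W^*)|\le CN^{\alpha-1/6}(1+\Ov_{ii}/N)$. At bad times every integrand is at most $CN\Ov_{ii}$. By \eqref{g1}, both brackets are at most $C\eta\Theta+N^{-9}$. Therefore
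\begin{align}
\Bigl|\int_I\frac p{\sigma^2}\Bigl(\frac{\Ov_{ii}}N-\sigma^2\Bigr)dt\Bigr|
&\le2\eps_0(|I|+\Theta)+CN^\nu\sqrt{\eta\Theta}+N^{-2}\nonumber\\
&\le3\eps_0(|I|+\Theta)+N^{3\nu}\eta.\label{self}
\end{align}
The functions $p$ and $\sigma$ are bounded above and below on $K$. For small $\eps_0$ we can thus absorb $\Theta$ on the right side, and we obtain
\begin{align}\label{apriori}
\frac1N\int_I\Ov_{ii}\,dt\le C(|I|+N^{3\nu}\eta).
\end{align}
Let $h_0:=N^\alpha\eta$. By \eqref{sde}, \eqref{mod}, \eqref{drift} and \eqref{apriori},
\begin{align}\label{osc}
|\lambda_i(t)-\lambda_i(t')|\le CN^\nu\sqrt{h_0}\qquad\text{for }t,t'\in I,\ |t-t'|\le2h_0.
\end{align}
So $p/\sigma^2$ varies by $o(1)$ on an interval whose length lies in $[h_0,2h_0]$. For such an interval, \eqref{self} and \eqref{apriori} bound the left side of \eqref{m2} by $C\eps_0|I|$. A longer interval can be partitioned into such intervals, and a shorter one contributes at most $Ch_0$. This proves \eqref{m2}.

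\medskip\noindent\emph{The off-diagonal overlap.}
Suppose that also $(t,\lambda_j(t))\in K$ on $I$. Put
\[
\Delta:=\lambda_i-\lambda_j,\qquad\varrho:=N^{-1}\|P_i-P_j\|_2^2,\qquad\theta:=\theta_{ij},\qquad r:=N^\alpha\sqrt\eta.
\]
We first show that little time is spent in $\{|\Delta|\le r\}$.

Projecting $P_i-P_j$ onto $u_j^\perp$ gives $N\varrho\ge\Ov_{ii}\sin^2\theta$. Choose the phases so that $u_j=u_i\cos\theta+q\sin\theta$ with a unit vector $q\perp u_i$. Then $(P_i-P_j)q=-q-2u_i\cot\theta$, so $N\varrho\ge\sin^{-2}\theta$. Together these bounds give $N\varrho\ge\Ov_{ii}^{1/2}$. At a time which is not bad for $i$, we have
\[
\Ov_{ii}^{-1}=|v_i^*u_i|^2\le\eta^2u_i^*\wG u_i\le C\eta,\qquad \sin^2\theta\ge\frac{|\Delta|^2}{|\Delta|^2+C\eta}.
\]
At such a time it follows that
\begin{align}\label{speed}
N\varrho\ge c\eta^{-1/2},\qquad\text{and}\qquad
\frac\varrho{|\Delta|^2+\eta^{3/2}}\ge\frac c{N\eta r^2}=cN^{1-4\alpha}\quad\text{if }|\Delta|\le r.
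\end{align}

Let $h_1:=N^{-1+5\alpha}\le N^{-3/4}$, and consider $I'=[t_1,t_1+h_1]\subset I$ with $t_1\in h_1\mathbb Z$. The local martingale
\[
m(t):=\Delta(t_1)+\int_{t_1}^t\tr\bigl((P_i-P_j)\,dJ\bigr)
\]
has $d\langle m,\overline m\rangle_t=\varrho\,dt$ and $d\langle m,m\rangle_t=2\tau\,dt/N$. By \eqref{drift}, $|m-\Delta|\le Ch_1\le\eta^{3/4}$ on $I'$. Define
\[
w(\zeta):=(|\zeta|^2+\eta^{3/2})^{-1},\qquad\ell(\zeta):=1+\log(1+\eta^{-3/2}|\zeta|^2),\qquad f:=\ell^2.
\]
Then $w(\Delta)\le Cw(m)$ and $\ell(m)\le C\log N$ on $I'$. Direct differentiation gives
\[
\partial\bar\partial f\ge2w,\qquad|\partial^2f|\le4\ell w,\qquad|\partial f|^2\le4\ell^2w\le C\eta^{-3/2}.
\]
Put $Q:=\int_{I'}w(m)\varrho\,dt$. We apply It\^o's formula to $f(m)$, and \eqref{mod} to its martingale part:
\[
2Q\le C(\log N)^2+CN^\nu(\log N)\sqrt Q+\frac{C\log N}N\int_{I'}w(m)\,dt.
\]
By the first bound in \eqref{speed} and Lemma \ref{key}, the last term is at most $C\eta^{1/2}(\log N)Q+1$. Hence $Q\le N^{3\nu}$. By the second bound in \eqref{speed}, the time spent in $\{|\Delta|\le r\}$ during $I'$ is at most $CN^{-1+4\alpha+3\nu}\le N^{-\alpha/2}h_1$. Summing over $I'$, we get
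\begin{align}\label{occ}
\bigl|\{t\in I:|\Delta(t)|\le r\}\bigr|\le N^{-\alpha/2}|I|+2h_1.
\end{align}

Finally, we use $|\Ov_{ij}|\le(\Ov_{ii}\Ov_{jj})^{1/2}\cos\theta$. If $|I|<h_0$, then \eqref{m3} follows from \eqref{apriori}. Otherwise, partition $I$ into intervals with lengths in $[h_0,2h_0]$. By \eqref{osc}, on each of them either $|\Delta|\le r$ throughout or $|\Delta|\ge r/2$ throughout. The total length of the intervals of the first kind is bounded by \eqref{occ}. On those of the second kind, \eqref{g3} gives $\cos\theta\le CN^{-\alpha}$, except at times bad for $i$. The bad times contribute at most $N^{-2}$, by the Cauchy--Schwarz inequality, Lemma \ref{key} and \eqref{apriori} for $j$. Applying \eqref{apriori} on each interval, we obtain
\[
\frac1N\int_I|\Ov_{ij}|\,dt\le CN^{-\alpha/2}|I|+Ch_1.
\]
This proves \eqref{m3}.\qed

\subsection{Proof of Lemma \ref{key}}

Replace $(a_t,\phi)$ by $(\Lambda(t),\phi_N)$ in \eqref{defy} and \eqref{coef}. We have $\sup_{t\le T}\|\Lambda(t)\|\le C$ w.o.p. By asymptotic freeness and Gaussian concentration \cite{AGZ}, together with a net in $t$, each $*$-moment of $\Lambda(t)$ is w.o.p.\ within any fixed distance of that of $a_t$, uniformly in $t\le T$. By polynomial approximation and the strict monotonicity in \eqref{defy}, the new functions $y,\rho,\beta,\sigma$ are then as close as we wish to the old ones, uniformly on $K$.

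We condition on a path of $H$ with these properties and fix $t$. In this subsection $\Lambda=\Lambda(t)$ is deterministic, $X=\Lambda+W$, $M=\Lambda-z$, and $y,R,\wR,\rho,\beta,\sigma,p$ denote the new functions. We have $y\ge c$ on the section $K_t$. By Fubini's theorem and Markov's inequality, it suffices to show, uniformly in these data and for every $D$ and $\eps_0$, that
\begin{align}\label{goal}
\E\sum_i\Ov_{ii}\1\{t\text{ is bad for }i\}\le N^{-D}.
\end{align}

We compare with a model in which the eigenvector is independent of the noise. For $z\in K_t$, let $g$ be a centered complex Gaussian vector with covariance $R$, and let $\widehat X$ be an independent copy of $X$. Put
\[
\hat u:=g/|g|,\qquad\widehat Y:=\widehat X-z,\qquad X^z:=z+\widehat Y(1-\hat u\hat u^*).
\]
Thus $\hat u$ is an eigenvector of $X^z$ with eigenvalue $z$.

\begin{lemma}\label{palm}
For every Borel set $\mathcal B$ of triples,
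\[
\E\sum_i\Ov_{ii}\1\{\lambda_i\in K_t,\ (\lambda_i,u_iu_i^*,X)\in\mathcal B\}
\le CN^4\sup_{z\in K_t}\P\bigl((z,\hat u\hat u^*,X^z)\in\mathcal B\bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
If $Xu=zu$, then $X-z=\bigl(\begin{smallmatrix}0&w^*\\0&Y'\end{smallmatrix}\bigr)$ with respect to $\C u\oplus u^\perp$. The Jacobian of this partial Schur decomposition is a constant times $|\det Y'|^2$ \cite{Fyo,MO}. Also
\[
\Ov\,|\det Y'|^2=\bigl(1+w^*(Y'^*Y')^{-1}w\bigr)\det(Y'^*Y')=\det(Y'^*Y'+ww^*).
\]
Let $\Gamma_u$ be the determinant of the compression of $\widehat Y^*\widehat Y$ to $u^\perp$. Since $Wu=-Mu$, we obtain, for measurable $\Psi\ge0$,
\begin{align}\label{schur}
\E\sum_i\Ov_{ii}\Psi(\lambda_i,u_iu_i^*,X)
=c_N\iint e^{-N|Mu|^2/s}\,\E\bigl[\Gamma_u\,\Psi\bigl(z,uu^*,z+\widehat Y(1-uu^*)\bigr)\bigr]\,du\,dz.
\end{align}
Here $du$ is the uniform measure on the unit sphere and $dz$ is Lebesgue measure.

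We have $|\det\widehat Y|^2=\Gamma_u|n^*\widehat Yu|^2$, where $n$ is a unit normal to $\widehat Y(u^\perp)$. Given $\widehat Y(1-uu^*)$, the variable $n^*\widehat Yu$ is Gaussian, with bounded mean and variance $s/N$. Put $d(z):=\E|\det\widehat Y|^2$. Using Lemma \ref{lemA3}, we find
\[
\E\,\Gamma_u\ge c\,d(z),\qquad(\E\,\Gamma_u^2)^{1/2}\le\frac Ns\bigl(\E|\det\widehat Y|^4\bigr)^{1/2}\le CN^2d(z).
\]
Let $\chi_z$ be the probability measure proportional to $e^{-N|Mu|^2/s}du$. By the Cauchy--Schwarz inequality, the $u$-integral in \eqref{schur} for $\Psi=\1_{\mathcal B}$ is at most the one for $\Psi=1$, multiplied by
\[
CN^2\Bigl(\int\P\bigl((z,uu^*,z+\widehat Y(1-uu^*))\in\mathcal B\bigr)\,\chi_z(du)\Bigr)^{1/2}.
\]
In view of \eqref{bkms}, it remains to show that $\chi_z$ is at most $C$ times the law of $\hat u$.

Put $x(u):=u^*R^{-1}u/s=(|Mu|^2+y)/s$. The law of $\hat u$ is proportional to $x^{-N}du$. So the density of $\chi_z$ with respect to it is proportional to $e^{-N(x-1-\log x)}\le1$. We have $x(\hat u)=g^*R^{-1}g/(s|g|^2)$. By \eqref{defy}, the numerator and the denominator both have mean $N$, and their variances are $O(N)$. Hence $|x(\hat u)-1|\le CN^{-1/2}$ with probability at least $1/2$. The normalizing constant is therefore at least $c$.
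\end{proof}

By Lemma \ref{palm}, it suffices to verify the required inequalities w.o.p.\ for $(z,\hat u,X^z)$, uniformly in $z\in K_t$. We write $u=\hat u$ and $Y=\widehat Y(1-uu^*)$, and denote the two resolvents of $\widehat Y$ by $G_0$ and $\wG_0$. By concentration of Gaussian quadratic forms, for every bounded deterministic $B$,
\begin{align}\label{hw}
u^*Bu=s\,\phi_N(RB)+O(N^{-1/3})\qquad\text{w.o.p.}
\end{align}
Since $\tr(\xi_2W^*)=-u^*M^*u$, this gives the second inequality in \eqref{g2}.

Next, $YY^*=\widehat Y\widehat Y^*-\widehat Yuu^*\widehat Y^*$ is a perturbation of rank one. So $|\tr\,G-\tr\,G_0|\le\eta^{-2}$, and Lemma \ref{lemA2} gives the first inequality in \eqref{g1}. We have $1-u^*\widehat Y^*\wG_0\widehat Yu=\eta^2u^*G_0u$. Let $x$ be $u$ or $Mu$, which are independent of $\widehat Y$. The Sherman--Morrison formula and Lemma \ref{lemA2} give, w.o.p.,
\begin{align}\label{sm}
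\eta\,x^*\wG x=\eta\,x^*\wG_0x+\frac{|x^*\wG_0\widehat Yu|^2}{\eta\,u^*G_0u}
=\sqrt y\,x^*\wR x+\frac{|x^*\wR Mu|^2}{\sqrt y\,u^*Ru}+o(1).
\end{align}
Take $x=u$, and use \eqref{hw} and $\wR M=MR$. The right side becomes
\[
\frac s{\sqrt y}\Bigl(y\,\phi_N(R\wR)+\frac{|\phi_N(R^2M)|^2}{\phi_N(R^2)}\Bigr)+o(1)=\frac p{\sigma^2}+o(1).
\]
This is the second inequality in \eqref{g1}.

For \eqref{g3}, let $z'\in K_t$ be another eigenvalue of $X^z$, with eigenvector $u\cos\theta+q\sin\theta$, where $q\perp u$ is a unit vector. As $X^zq=\widehat Xq$, we have $(\widehat X-z')q=(z'-z)\cot\theta\,u$. Let $\wG_0(z')$ be the resolvent corresponding to $\widehat X-z'$. Then
\[
|z-z'|^2\cot^2\theta\ u^*\wG_0(z')u=q^*(\widehat X-z')^*\wG_0(z')(\widehat X-z')q\le1.
\]
By Lemma \ref{lemA2} on an $N^{-10}$-net, w.o.p.\ $\eta\,u^*\wG_0(z')u\ge c$ for all $z'\in K_t$. This gives \eqref{g3}.

It remains to prove the first inequality in \eqref{g2}. Formula \eqref{sm} also holds with $\eta$ replaced by $\eta_1:=N^{-2/3}$, and its right side is bounded. We apply Lemma \ref{palm} to $X$ with $x=u$, and to $X^*$ with the other choice of $x$. For the eigenvectors of $X$ this gives
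\begin{align}\label{two}
u^*\wG(\eta_1)u\le C/\eta_1,\qquad v^*MG(\eta_1)M^*v\le C/\eta_1,
\end{align}
apart from exceptions which are negligible in the sense of \eqref{goal}. Since $v^*W=-v^*M$,
\[
|\tr(\xi_1W^*)|=\Ov^{1/2}\,|v^*MY^*\wG u|.
\]
Expand the right side in the singular vectors of $Y$. For a singular value $\varsigma$, use
\[
\frac\varsigma{\varsigma^2+\eta^2}\le\frac{\eta_1^2/\eta}{\varsigma^2+\eta_1^2}+\frac2{(\varsigma^2+\eta_1^2)^{1/2}}.
\]
The Cauchy--Schwarz inequality and \eqref{two} give $|v^*MY^*\wG u|\le C(\eta_1/\eta+\eta_1^{-1/2})\le CN^{1/3}$. This proves \eqref{goal}, and the proofs of Lemma \ref{key} and Theorem \ref{thm1} are complete.\qed

\subsection{Proofs of Proposition \ref{prop1} and Theorem \ref{thm2}}

Let $F(t,z,y):=\phi(\log(M^*M+y))$, where $y>0$ is for the moment a free variable. Subscripts denote derivatives. We have
\[
F_y=\phi(R),\qquad F_z=-\phi(RM^*),\qquad F_{z\bar z}=y\,\phi(R\wR).
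\]
Under $M\to M+E$, the second order term of $F$ is $y\phi(RE^*\wR E)-\re\,\phi((RM^*E)^2)$. The free It\^o formula \cite{BS} therefore gives, as in Hall and Ho \cite{HH},
\begin{align}\label{hj}
F_t=|\tau|\,yF_y^2-\tau\,\re(F_z^2).
\end{align}
From now on $y=y(t,z)$, so that $F_y=1/s$. Put $r_k:=\phi(R^k)=\phi(\wR^k)$. Differentiating $F_y=1/s$ and using \eqref{hj}, we find
\begin{gather}
y_z=\frac{\phi(R^2M^*)}{r_2},\qquad y_t+2\tau\,\re(\beta y_z)=\frac1{s^2r_2}-\frac{2|\tau|y}s,\label{y1}\\
r_2\,y_{z\bar z}=\phi(R\wR)-y\,\phi(R^2\wR+R\wR^2)-4\,\re\bigl(\phi(R^3M^*)y_{\bar z}\bigr)+2r_3|y_z|^2.\label{y2}
\end{gather}
By \eqref{pot} below, $L=F-y/s$ on $\Omega$. Together with \eqref{hj} and \eqref{y1}, this proves \eqref{intr}.

\begin{proof}[Proof of Proposition \ref{prop1}]
The coefficients are locally Lipschitz in $z$, so the solution is unique until it leaves all compact subsets of $\Omega$. Its generator is $\mathcal L=\partial_t+\tau(\beta\partial_z+\bar\beta\partial_{\bar z})+\sigma^2\partial_z\partial_{\bar z}$. From \eqref{y1} and $\pi\rho=y\phi(R\wR)+r_2|y_z|^2$ we get
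\begin{align*}
\mathcal L\log y&=-\frac{2|\tau|}s+\frac1{s^2yr_2}+\frac1{s^2\pi\rho}\Bigl(y_{z\bar z}-\frac{|y_z|^2}y\Bigr)
=-\frac{2|\tau|}s+\frac{\phi(R\wR)+r_2\,y_{z\bar z}}{s^2\pi\rho\,r_2}.
\end{align*}
The last numerator is a sum of squares. Indeed, $MR^2M^*=\wR-y\wR^2$ and $M^*\wR^2M=R-yR^2$, so \eqref{y2} gives
\[
\phi(R\wR)+r_2\,y_{z\bar z}=\phi\bigl(|R^{1/2}(M-y_{\bar z})R|^2\bigr)+\phi\bigl(|\wR(M-y_{\bar z})\wR^{1/2}|^2\bigr)\ge0.
\]
Hence $\log y(t,Z_t)+2|\tau|\gamma^{-1}\log t$ is a local submartingale. It is bounded above on $[t_0,T]$, because $y\le s$. By optional stopping, the probability that $y(t,Z_t)$ reaches a small level $\kappa$ before time $T$ is at most $C/\log(1/\kappa)$. The sets $\{t_0\le t\le T,\ y\ge\kappa\}$ are compact, and the claim follows as $\kappa\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\mathcal E_{N,n}$ be the event of Theorem \ref{thm1} for $\eps=1/n$ and $K_n:=\{t_0\le t\le t_0+n,\ y\ge1/n\}$. Choose $n=n(N)\to\infty$ so slowly that $\P(\mathcal E_{N,n}^c)\le N^{-n}$. Let $\mathcal G_N$ consist of the matrices $X$ with simple spectrum such that $\P(\mathcal E^c_{N,n(N)}\mid J(t_0)=X)\le1/N$. Then $J(t_0)\in\mathcal G_N$ w.o.p., by Markov's inequality.

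(i) Fix $n$, and extend $\sigma$ and $\beta$ from $K_n$ to bounded continuous functions which are Lipschitz in $z$. When the first of the $k$ paths leaves $K_n$, continue all of them by independent solutions of the extended equation. By \eqref{sde}, \eqref{qv} and Theorem \ref{thm1}, the drift and the brackets of this modified process differ from the integrals of the limiting coefficients by $o(1)$ in probability, locally uniformly in time. By \cite[Chapter 7, Theorem 4.1]{EK}, it converges to $k$ independent solutions of the extended equation. By Proposition \ref{prop1}, these solutions stay in $\{y\ge2/n\}$ up to any fixed time, with probability tending to one as $n\to\infty$. This proves (i).

(ii) Stop the paths when one of them leaves a fixed small neighbourhood of its starting point. By Theorem \ref{thm1}, during a time $O(h_N)$ the drift and the brackets are $O(h_N)$. So the displacements are $O(\sqrt{h_N})$ in probability, the stopping is irrelevant, and the rescaled drift vanishes. By \eqref{qv}, \eqref{m2}, \eqref{m3} and the continuity of $\sigma$, the rescaled brackets converge to those of $k$ independent standard complex Brownian motions. The martingale central limit theorem \cite[Chapter 7, Theorem 1.4]{EK} gives (ii).

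(iii) \'Sniady \cite{Sniady} proved that if bounded matrices converge in $*$-moments to $b$, and an independent Ginibre matrix with entries of variance $s/N$ is added, then the eigenvalue distribution converges to the Brown measure of $b+\mathsf c_s$. We apply this conditionally on $H$. It shows that the eigenvalue distribution of $J(t_0)$ converges to $\mu_{t_0}$, which is carried by $\Omega_{t_0}$ by Lemma \ref{lemA4}. By (i), two paths with uniformly chosen distinct labels converge on $[t_0,\infty)$ to independent solutions of \eqref{limit} with initial law $\mu_{t_0}$. Hence the empirical average of a bounded continuous functional has the right limiting mean, and its variance tends to zero. As $t_0>0$ is arbitrary, we have convergence on $C((0,\infty),\C)$.

Now let $0<t_1<t_2\le1$ and $V_N(t):=N^{-1}\E\sum_i|\lambda_i(t)|^2$. Lemma \ref{lemfb} for $\xi_2$, Doob's inequality and $\E\|W(t)\|^2\le Ct$ give
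\[
\frac1N\sum_i\E\sup_{t_1\le t\le t_2}\Bigl|\int_{t_1}^tb_i\,dt'\Bigr|^2\le Ct_2,
\]
with $C$ independent of $t_1$. So the local martingale $\lambda_i(t)-\tau\int_{t_1}^tb_i\,dt'$ has a square integrable supremum and is a martingale. Orthogonality of its increments and Doob's inequality yield
\begin{align}\label{zero}
\frac1N\sum_i\E\sup_{t_1\le t\le t_2}|\lambda_i(t)-\lambda_i(t_1)|^2\le8\bigl(V_N(t_2)-V_N(t_1)\bigr)+C\sqrt{t_2}.
\end{align}
By continuity this also holds for $t_1=0$.

For $t>0$ we have $V_N(t)\to V(t):=\int|z|^2d\mu_t$, and $V(t)\to V(0)$ as $t\downarrow0$ by Lemma \ref{lemA4}. Letting $N\to\infty$ in \eqref{zero} with $t_1>0$ shows that $Z_t$ converges almost surely as $t\downarrow0$. The limit has law $\mu_0$. If the eigenvalue distribution of $A_N$ converges to $\mu_0$, then $V_N(0)\to V(0)$. In that case the right side of \eqref{zero}, with $t_1=0$, tends to zero as $N\to\infty$ and then $t_2\to0$. This gives convergence on $C([0,\infty),\C)$. The converse follows by taking the marginal at $t=0$.
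\end{proof}

\subsection{Proof of Corollary \ref{cor1}}

Write $J(1)=X^\circ+\zeta$ with $\zeta:=\phi_N(J(1))$. The scalar $\zeta$ is a complex Gaussian of variance $N^{-2}$, independent of the labelled traceless matrix $X^\circ$. Put $\lambda_1^\circ:=\lambda_1(1)-\zeta$. Conditioning on $\lambda_1(1)=z$ sets $\zeta=z-\lambda_1^\circ$ and weights the law of $X^\circ$ by
\[
\frac{N^2e^{-N^2|z-\lambda_1^\circ|^2}}{\pi\rho_N(z)},\qquad
\pi\rho_N(z)=e^{-N|z|^2}\sum_{k<N}\frac{(N|z|^2)^k}{k!}\longrightarrow1,
\]
where $\rho_N$ is the density of one Ginibre eigenvalue. Let $\widetilde\P$ be $\P$ with this weight. The conditioned process $(J(t))_{t\ge1}$ has the law of $J(t)+z-\lambda_1(1)$ under $\widetilde\P$.

The weight is at most $CN^2$, and it depends only on the data at time $1$. So under $\widetilde\P$ we have $J(1)\in\mathcal G_N$ and $|z-\lambda_1(1)|\le N^{-1/2}$ w.o.p., and the dynamics after time $1$ is unchanged. A scalar shift does not change the increments of the eigenvalues. By passing to subsequences, the convergence in Theorem \ref{thm2}(i) and (ii) is uniform over $X_N\in\mathcal G_N$ and over starting points in a compact subset of $\Omega_1$. By Remark \ref{rem1}, $\sigma^2(t,z)=1-|z|^2/t$. Both assertions now follow from $\lambda^{\rm st}_i(t)=e^{-t/2}\lambda_i(e^t)$.\qed

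\appendix
\section{Appendix: Tools and basic properties}

\begin{lemma}[Increments of local martingales]\label{lemA1}\ \\
Let $0<\nu<1$, and let $m$ be a continuous complex local martingale on a compact interval. For $N\ge N_0(\nu)$, the following holds outside an event of probability $e^{-N^\nu}$: if the total bracket $\langle m,\overline m\rangle$ is at most $e^{(\log N)^3}$, then \eqref{mod} holds for all subintervals $I$.
\end{lemma}

\begin{proof}
The real and imaginary parts of $m$ are time-changed Brownian motions. It is therefore enough to bound the increments of a Brownian motion on $[0,e^{(\log N)^3}]$. Take a grid of mesh $N^{-10}$. For two grid points at distance $d$, the increment exceeds $N^\nu\sqrt d/2$ with probability at most $2e^{-N^{2\nu}/8}$. The oscillation in one cell exceeds $N^{-4}$ with probability at most $4e^{-N^2/8}$. A union bound finishes the proof.
\end{proof}

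\begin{lemma}[Isotropic local law, \cite{CEHS}]\label{lemA2}\ \\
Let $Y=M+W$, where $M$ is deterministic, $\|M\|\le C$, and $W$ has independent centered complex Gaussian entries of variance $s/N$, $c\le s\le C$. Assume that $\phi_N((M^*M+y)^{-1})=1/s$ for some $y\ge c$. Let $N^{-1+\alpha}\le\eta\le N^{-\alpha}$, and let $x,x'$ be deterministic unit vectors. Then, w.o.p.\ and uniformly in these data,
\[
|x^*(\eta G-\sqrt yR)x'|+|x^*(\eta\wG-\sqrt y\wR)x'|+|x^*(\wG Y-\wR M)x'|\le N^{-\alpha/3}.
\]
\end{lemma}

\begin{proof}
The resolvent of $\bigl(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\bigr)$ at $\sqrt{-1}\eta$ has the blocks $\sqrt{-1}\eta\wG$, $\wG Y$, $Y^*\wG$ and $\sqrt{-1}\eta G$. Its deterministic approximation is the same matrix with $(Y,\eta)$ replaced by $(M,\omega)$, where $\omega>0$ solves
\begin{align}\label{omega}
\omega=\eta+s\omega\,\phi_N\bigl((M^*M+\omega^2)^{-1}\bigr).
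\end{align}
The single resolvent local law of \cite[Section 2.2]{CEHS} states that, for every $\delta>0$, the matrix elements of the difference between deterministic unit vectors are w.o.p.\ at most $N^\delta(N\eta)^{-1/2}$, provided that the self-consistent density at $0$ is bounded below. This density equals $\sqrt y/(\pi s)$. Finally, \eqref{omega} gives
\[
\eta/\omega=s(\omega^2-y)\,\phi_N\bigl(R(M^*M+\omega^2)^{-1}\bigr),
\]
so $\omega=\sqrt y+O(\eta)$.
\end{proof}

\begin{lemma}[Moments of determinants]\label{lemA3}\ \\
For $W$ as in Lemma \ref{lemA2} and every deterministic $M$,
\[
\E|\det(M+W)|^4\le(N+2)^2\bigl(\E|\det(M+W)|^2\bigr)^2.
\]
\end{lemma}

\begin{proof}
We use a duality formula of Grela \cite{Grela}, whose proof we recall. For a $k\times k$ matrix $Q$ with singular values $q_1,\cdots,q_k$, put
\[
\Phi(M,Q):=\det\begin{pmatrix}1\otimes Q&M\otimes1\\-M^*\otimes1&1\otimes Q^*\end{pmatrix}=\prod_{j=1}^k\det(M^*M+q_j^2).
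\]
A second derivative of a determinant with respect to two entries changes sign when the two column indices are exchanged. It follows that the Laplacians of $\Phi$ in $M$ and in $Q$ agree. As $\Phi$ is a polynomial, the two heat flows agree too. Thus $\E\,\Phi(M+W,0)=\E\,\Phi(M,Q)$, where $Q$ has Gaussian entries of variance $s/N$.

Put $\psi(x):=e^{-x}\det(M^*M+sx/N)$. The cases $k=1,2$ read
\[
\E|\det(M+W)|^2=\int_0^\infty\psi\,dx,\qquad
\E|\det(M+W)|^4=\frac12\int_0^\infty\!\!\int_0^\infty(x-x')^2\psi(x)\psi(x')\,dx\,dx'.
\]
The last expression is at most $\int\psi\int x^2\psi$. The polynomial $e^x\psi$ has degree $N$ and nonnegative coefficients, so $\int x^2\psi\le(N+2)^2\int\psi$.
\end{proof}

\begin{lemma}[Brown measures]\label{lemA4}\ \\
We have $\mu_t(\Omega_t)=1$ for $t>0$, and $\mu_t\to\mu_0$ weakly as $t\downarrow0$.
\end{lemma}

\begin{proof}
We use the formulas of Zhong \cite{Zhong} and the density bound of \cite{BYZ}. Let $b$ be a bounded operator, let $M=b-z$, and let $\mu^{(s)}$ be the Brown measure of $b+\mathsf c_s$. Zhong's formula for the Fuglede--Kadison determinant can be written as
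\begin{align}\label{pot}
\int\log|z-w|^2\mu^{(s)}(dw)=\sup_{y>0}\bigl\{\phi(\log(M^*M+y))-y/s\bigr\}.
\end{align}
By monotone convergence of these potentials, $\mu^{(s')}\to\mu^{(s)}$ as $s'\uparrow s$, and $\mu^{(s)}$ tends to the Brown measure of $b$ as $s\downarrow0$.

The subordination formula of \cite{Zhong} states that
\[
\partial_z\,\phi\bigl(\log(|M+\mathsf c_s|^2+\eta^2)\bigr)=-\phi(RM^*),
\]
where $R$ is taken at $y=\omega^2$ and $\omega$ solves \eqref{omega} with $\phi$ in place of $\phi_N$. Differentiating in $\bar z$, we find the density $\rho_\eta$ of the regularized Brown measure:
\[
\pi\rho_\eta=\omega^2\phi(R\wR)+\frac{|\phi(R^2M)|^2}{\phi(R^2)+\eta/(2s\omega^3)}.
\]
The Cauchy--Schwarz inequality and $\phi(R)\le1/s$ give
\[
\pi\rho_\eta\le1/s,\qquad\pi\rho_\eta\le\omega^2\phi(R^2)(1+2\omega/\eta).
\]
Let $f(z):=\phi(|M|^{-2})\in(0,\infty]$. If $f(z)<1/s$, then $\omega/\eta\le(1-sf(z))^{-1}$, and $\rho_\eta(z)\to0$ as $\eta\downarrow0$ by dominated convergence. Weak convergence with uniformly bounded densities implies convergence on every bounded Borel set. Hence $\mu^{(s)}(f<1/s)=0$. For $s'<s$ this gives $\mu^{(s')}(f\le1/s)=0$, and letting $s'\uparrow s$ gives $\mu^{(s)}(f\le1/s)=0$ in the same way. With $b=a_t$ this is the first claim.

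By the push-forward theorem of \cite{Zhong}, $\mu_t$ is the image of the Brown measure of $a+\mathsf c_t$ under $z\mapsto z-\tau t\lim_{\eta\downarrow0}\phi(RM^*)$, where now $b=a$ and $s=t$. Since $|\phi(RM^*)|^2\le\phi(R)\le1/t$, this map moves points by at most $\sqrt t$. The second claim follows.
\end{proof}

\end{document}
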